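\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[subsection]
\newenvironment{defi}{\begin{definition}\rm}{\end{definition}}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemm}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}
\newtheorem{theo}[definition]{Theorem}
\newtheorem{construction}[definition]{Construction}
\newenvironment{cons}{\begin{construction}\rm}{\end{construction}}
\newtheorem{example}[definition]{Example}
\newenvironment{exam}{\begin{example}\rm}{\end{example}}
\newenvironment{proo}{{\flushleft\bf Proof :}}{\hfill$\square$\vspace{4mm}}
\def\itemn#1{\item[\hspace{0.6mm}{\rm (#1)}]}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cN{\mathcal N}
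\def\cO{\mathcal O}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\bbA{\mathbb A}\def\bbP{\mathbb P}\def\bbQ{\mathbb Q}\def\bbZ{\mathbb Z}
\def\rB{\mathrm B}\def\olog{\omega_{\log}}\def\diag{{\rm diag}}

\begin{document}

\begin{center}
{\bf\Large Stable reduction of maps to a wild stack}

\bigskip
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

Consider a curve over the fraction field $K$ of a discrete valuation ring $R$, and a morphism from this curve to a proper algebraic $R$-stack $\cX$ with finite diagonal. If $\cX$ is a scheme, then after a finite extension of $K$ the morphism has a canonical limit, a Kontsevich stable map. The same holds if $\cX$ is tame, provided the source may acquire cyclic stabilizers at finitely many points \cite{AV}, \cite{AOV}. For wild stacks this fails. Take $\cX=\rB G$ with $G=\bbZ/p\bbZ$, and the morphism given by an \'etale $p$-isogeny of elliptic curves with supersingular reduction. The isogeny becomes inseparable, so the morphism does not extend to the generic point of the special fibre, and no change at finitely many points can help. Yet the isogeny has a limit: it is a nodal curve $Y$ on which $G$ acts, trivially on one component, and $[Y/G]$ still maps to $\cX$. We prove that a limit of this kind always exists. By a {\em stable map} we mean a representable morphism $f\colon\cC\to\cX$ from a one-dimensional stack which is nodal in the smooth topology, with markings $\Sigma$, such that $\omega_\cC(\Sigma)$ is $f$-ample. The components of $\cC$ may have nontrivial generic stabilizers.

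\medskip

\noindent{\bf Theorem~:} {\em Let $\cX$ be a proper algebraic stack with finite diagonal over a noetherian scheme $S$, whose coarse moduli space is projective over $S$. The $n$-marked stable maps to $\cX$ for which the degree of the map and the degree of $\omega_\cC(\Sigma)$ are fixed form a proper algebraic $S$-stack with finite diagonal. If $\cX$ is tame, the stack of twisted stable maps of Abramovich, Olsson and Vistoli is an open and closed substack of it.}

\medskip

See theorem \ref{theoMain} and corollary \ref{coroTame}. The stabilizers of $\cX$ may be nonreduced, noncommutative and of any order. We now explain where the question comes from and what was known.

In \cite{AOV}, \S~1.3, the authors use the isogeny above to show that their properness theorem fails beyond tame targets, and they expect that going further takes substantially new ideas. The main case of interest is the reduction at $p$ of Galois covers of curves. One approach keeps the quotient curve and lets the group degenerate. It starts with Raynaud \cite{Ra} and continues with Abramovich's group scheme \cite{Ab} and Romagny's effective model \cite{Ro}. For covers of degree $p$ it gives the proper stack of Abramovich and Romagny \cite{AR}. In degree $p^2$ the effective model need not act generically freely on the special fibre (\cite{Ro}, \S~2.2), so the torsor structure is lost. Another approach studies the closure of the characteristic zero locus; see Abramovich--Oort \cite{AO}, Hippold \cite{Hi} for degree $p$, and Temkin \cite{Te} for modular curves.

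Here we keep the target and accept the stabilizers. For $\cX=\rB G$ this gives a stable reduction theorem for torsors and actions of an {\em arbitrary} finite flat group scheme $G$ (corollary \ref{coroG}). When $G$ is constant, the limit is the classical equivariant stable model, as in \cite{BR}. When $G$ is not \'etale, the action need not extend to the stable model, the generic torsor may be singular or nonreduced, and the existence of a nodal limit is the main difficulty. The theorem does not assert that the moduli stack is flat over $S$, so it does not decide which covers lift to characteristic zero. Nor do we address the projectivity of its coarse space.

The key step is theorem \ref{theoNodal}. We cover $\cC$ by an ordinary curve $Y$, and we express the different of $Y\to\cC$ at all divisorial valuations by one piecewise linear formula (proposition \ref{propFormula}). The formula shows that a suitable model is log canonical, hence nodal. Several ideas are borrowed. The formula comes from a schematic closure, as does the effective model, but of a groupoid rather than a group. The function it computes is an analogue of the different function of \cite{CTT} and of the weight function of \cite{MN}. The use of log canonical singularities to produce unique limits goes back to \cite{KSB}. Sources with generic stabilizers appear for tame targets in \cite{CMU}, and reduced stacks finite over the target in \cite{Li}. Over a field, curves $Y$ with $[Y/G]$ smooth are essentially the $G$-normal curves of Brion \cite{Br}.

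Section 1 contains the proof and its applications. Section 2 computes some limits.

\section{Stable maps}

We fix $S$ and $\cX$ as in the theorem, the coarse space $X$ of $\cX$, and an $S$-ample line bundle $L$ on $X$. All pullbacks of $L$ are again written $L$. From now on $R$ is a complete discrete valuation ring over $S$, with uniformizer $\pi$, fraction field $K$ and algebraically closed residue field $k$. Over $R$ we write $\cX$ for $\cX_R$. To {\em enlarge} $R$ is to replace it by its normalization in a finite extension of $K$. We denote by $v$ the valuation of $\bar K$.

\subsection{Definitions, basic properties}\label{secDef}

We shall use four standard facts.

\begin{trivlist}
\itemn{i} A stack of finite type over a noetherian scheme, with finite diagonal, receives a finite surjective morphism from a scheme (\cite{EHKV}, theorem 2.7).

\itemn{ii} A {\em curve} over an algebraically closed field is a reduced proper algebraic stack of pure dimension $1$ with finite diagonal. The reduced substack at a closed point is the classifying stack of a finite group scheme. It is smooth, and it has codimension $1$ in every smooth chart. So an open property which is local in the smooth topology can be tested on charts in codimension $\leq1$. For instance, a curve is Cohen--Macaulay and its normalization is smooth.

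\itemn{iii} Let $\cC$ be an irreducible curve and $q\colon Y\to\cC$ a finite cover by a scheme, of degree $r$ over the generic point. The {\em degree} of a line bundle $N$ is $\deg(q^*N)/r$. Fibre products show that it does not depend on $q$. On a reducible curve we add the degrees on the components. The degree is locally constant in proper flat families of curves. Indeed it is enough to see this over $R$. There we may enlarge $R$, normalize the total space, and cover each component by a normal $R$-flat scheme; such a cover is flat in codimension $1$.

\itemn{iv} Let $T$ be a noetherian $S$-scheme, $\cN\to\cX_T$ a proper representable morphism and $D\subset\cN$ a closed substack. Let $D\to\bar D$ be a finite flat morphism of degree $2$ between stacks finite over $\cX_T$. Assume that $\cN$ and $\bar D$ are $T$-flat. Then we can {\em pinch} $\cN$ along $D\to\bar D$: apply \cite{Ar}, theorem 6.1 over the charts of $\cX_T$. The result is proper and representable over $\cX_T$, and its structure sheaf is the kernel of $\cO_\cN\to\cO_D/\cO_{\bar D}$. It is therefore $T$-flat and compatible with base change.
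\end{trivlist}

\begin{defi}
A curve is {\em nodal} if it is Gorenstein and the conductor $D$ in its normalization is reduced.
\end{defi}

It is equivalent to ask that the codimension $1$ local rings of a chart be regular or be nodes in the sense of \cite{Ko}, 1.41. A node is the quotient of a two-dimensional regular local ring by an element of order $2$ whose initial form is not a scalar multiple of a square. It is also equivalent to ask that the curve be obtained from a smooth curve by pinching a reduced divisor $D$ as in (iv). Indeed, the Gorenstein condition says that $D$ has twice the length of its image $\bar D$; and a pinched local ring has multiplicity $2$, so it is a hypersurface. Stabilizers may exchange the branches of a node, and in characteristic $2$ the map $D\to\bar D$ may be inseparable (example \ref{exPinch}).

Nodal curves are local complete intersections. So a flat family of nodal curves has an invertible dualizing sheaf $\omega$, the determinant of its cotangent complex. On the normalization of a fibre, it pulls back to $\omega(D)$.

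\begin{defi}\label{defStable}
An {\em $n$-marked stable map} over an $S$-scheme $T$ consists of:
\begin{trivlist}
\itemn{i} a proper flat stack $\cC\to T$ of finite presentation, whose geometric fibres are connected nodal curves;
\itemn{ii} disjoint effective Cartier divisors $\Sigma_1,\dots,\Sigma_n\subset\cC$, smooth over $T$ with nonempty connected geometric fibres, whose sum is written $\Sigma$;
\itemn{iii} a representable morphism $f\colon\cC\to\cX_T$ such that $\olog:=\omega_{\cC/T}(\Sigma)$ is $f$-ample.
\end{trivlist}
\end{defi}

A one-dimensional component of a geometric fibre of $f$ is a finite cover of a component of a fibre of $\cC\to T$ which is contracted in $X$. So the ampleness in (iii) means that $\olog$ has positive degree on all such contracted components.

Since $f$ is representable, isomorphisms of stable maps have no nontrivial $2$-automorphisms. Stable maps thus form a stack in groupoids $\cK_n(\cX)$. It is the disjoint union of the substacks $\cK_n(\cX;d,\kappa)$ where $\deg L=d$ and $\deg\olog=\kappa$, for $d,\kappa\in\bbQ$.

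\subsection{Models and their singularities}

A {\em family} over $R$ is a proper flat $R$-stack $\cC$ with fibres of pure dimension $1$, together with a representable morphism to $\cX$. A {\em slice} at a closed point $x\in\cC_k$ is the spectrum of the local ring of a smooth chart at a generic point of the preimage of $x$. It is a two-dimensional excellent scheme, whose residue field is usually imperfect.

A normal family with a divisor is {\em log canonical} (lc) if its slices are. Normalizing, blowing up singular points, and blowing up the points where a divisor fails to have normal crossings all commute with smooth base change. So Lipman's theorem \cite{Lip} provides log resolutions of families, and the lc property can be tested on the prime divisors of normal families which dominate the given one.

We quote two results on the spectrum $V$ of a two-dimensional normal local ring essentially of finite type over $R$.

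\begin{trivlist}
\itemn{A} Let $\Delta$ be a reduced divisor. If $(V,\Delta)$ is numerically lc, that is, lc for Mumford's pullback, then it is lc (\cite{Ta}, theorem 4.13), and $\Delta$ is regular or has a node (\cite{Ko}, theorem 2.31).
\itemn{B} Let $\Delta_1\neq0$ be reduced and $\Delta_2$ effective, without common component, with $K_V+\Delta_1+\Delta_2$ $\bbQ$-Cartier. If the different on the normalization of $\Delta_1$ has coefficients $\leq1$, then $(V,\Delta_1+\Delta_2)$ is lc (\cite{Ta}, theorem 5.1).
\end{trivlist}

We call a pair $(\cC,\Sigma)$ over $R$ {\em nodal} if $\cC$ is a family, $\cC_k$ is a nodal curve, and $\Sigma$ is a disjoint union of Cartier divisors smooth over $R$.

\begin{lemm}\label{lemLC}
\begin{trivlist}
\itemn{i} Let $(\cC,\Sigma)$ be nodal, and let $\cN$ be the normalization of $\cC$, with conductor $D$. Then $(\cN,D+\Sigma+\cN_k)$ is lc, and the geometric generic fibre of $\cC$ is nodal.
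\itemn{ii} Let $\cC$ be a normal family with reduced special fibre, and $\Sigma$ a reduced horizontal divisor. If $(\cC,\Sigma+\cC_k)$ is numerically lc, then $(\cC,\Sigma)$ is nodal.
\end{trivlist}
\end{lemm}

\begin{proo}
(i) The stack $\cC$ is Gorenstein, and it is smooth over $R$ at the generic points of $\cC_k$. Hence $D$ is horizontal, $\cN_k$ is reduced and birational to $\cC_k$, and $K_{\cN/R}+D$ is the pullback of $K_{\cC/R}$. By adjunction, the different of $D+\Sigma$ on the normalization of $\cN_k$ is the conductor of $\cC_k$ plus $\Sigma_k$. This divisor is reduced, so (B) applies. In particular $D$ is reduced. We may enlarge $R$ beforehand so that $\cN_K$ and $(D_K)_{\rm red}$ are smooth, and the second claim follows.

(ii) Apply (A) on a slice. If $\Sigma$ does not meet the slice, then $\cC_k$ is regular or has a node there. Otherwise $\Sigma+\cC_k$ has a node whose two branches are $\Sigma$ and $\cC_k$. They are then regular and transversal. So the slice is regular, $\Sigma$ is Cartier and irreducible on it, and $\Sigma_k$ is reduced, hence smooth.
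\end{proo}

\begin{prop}\label{propUnique}
Any isomorphism between the generic fibres of two stable maps over $R$ extends uniquely over $R$.
\end{prop}

\begin{proo}
Call the stable maps $\cC_1,\cC_2$ and identify their generic fibres. Let $U\to\cX$ be an affine smooth chart and $V_i=\cC_i\times_\cX U$. Then $V_i$ is the Proj of $\bigoplus_m\Gamma(V_i,\olog^m)$. It is enough to show that these two rings coincide inside the ring of the generic fibre.

Since $V_2$ is Cohen--Macaulay, a section of $\olog^m$ on the generic fibre extends to $V_2$ as soon as it is regular at the generic points of $V_{2,k}$. Take a normal family $\cN_3$ dominating the normalizations $\cN_1$ and $\cN_2$, and call $\varphi\colon\cN_3\to\cN_1$ the first map. A component $E$ of $\cC_{2,k}$ gives a divisor of multiplicity $1$ in $\cN_{3,k}$. Its log discrepancy for $(\cN_1,D+\Sigma+\cN_{1,k})$ is therefore its coefficient in $K_{\cN_3/R}-\varphi^*(K_{\cN_1/R}+D+\Sigma)$. This is nonnegative by lemma \ref{lemLC}(i). Hence sections of $\olog^m$ on $V_1$ are regular along $E$. We conclude by symmetry.
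\end{proo}

Now let $\cC_K$ be a smooth geometrically connected curve over $K$, with a representable morphism to $\cX$ and markings $\Sigma_K$. Its coarse space $C_K$ is a smooth projective curve. A {\em model} of $\cC_K$ is a normal family with this generic fibre. On a model, $\Sigma$ denotes the closure of $\Sigma_K$.

Let $C$ be a normal projective model of $C_K$ which maps to $X$. The normalization $\cC(C)$ of $C\times_X\cX$ in $\cC_K$ is a model, with coarse space $C$. Conversely, a model $\cC$ has a normal coarse space $C$, which is projective because $R$ is complete. Since $\cC$ is finite over $C\times_X\cX$, it equals $\cC(C)$. Recall also that a normal projective model of an ordinary curve is determined by the valuations of its special components, and that any proper subset of these components can be contracted (\cite{BLR}, 6.7, proposition 4).

\begin{lemm}\label{lemContract}
If $(\cC_K,\Sigma_K)\to\cX$ is stable, then every nodal model dominates a stable one.
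\end{lemm}

\begin{proo}
Let $\cC=\cC(C)$ be nodal but not stable. Some component $E$ of $\cC_k$ is contracted in $X$ and has $\deg_E\olog\leq0$. It is not the whole fibre, because the generic fibre is stable. Let $C\to C'$ contract its image. Then $C'$ maps to $X$, and we get $\varphi\colon\cC\to\cC'=\cC(C')$, an isomorphism outside $E$. The fibre $\cC'_k$ is reduced, since it is generically reduced and $\cC'$ is normal. Over a slice of $\cC'$, use Mumford's pullback to form the exceptional divisor
$$K_{\cC/R}+\Sigma+\cC_k-\varphi^*(K_{\cC'/R}+\Sigma'+\cC'_k).$$
It has degree $\leq0$ on every exceptional curve, so it is effective by negative definiteness. As $(\cC,\Sigma+\cC_k)$ is lc, the pair $(\cC',\Sigma'+\cC'_k)$ is numerically lc. By lemma \ref{lemLC}(ii) it is nodal. We conclude by induction on the number of components.
\end{proo}

\subsection{Existence}

We keep $(\cC_K,\Sigma_K)$ as above. The goal is theorem \ref{theoNodal}: after enlarging $R$, there is a nodal model.

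\begin{cons}\label{consCover}
Choose any model of $\cC_K$, cover it finitely by a scheme, and take a normal closure of function fields over $\bar K(C)$. After enlarging $R$, we get a smooth projective geometrically connected curve $Y$ and a finite flat morphism $q\colon Y\to\cC_K$ with two properties. First, some normal model of $Y$ maps to $\cX$. Second, $F=K(Y)$ is a normal, possibly inseparable, extension of $K(C)$. Let $H$ be the automorphism group of this extension and $r$ the degree of $q$.

A {\em divisorial point} $y$ is a valuation $v_y$ of $\bar K(Y)$ which extends $v$ and whose residue field is transcendental over $k$. A model $\cY$ of $Y$ is {\em admissible} if it is semistable and $H$-equivariant, and maps to $\cX$. Apply the stable reduction theorem to $Y$ marked by a large $H$-stable set of points. This shows that, after enlarging $R$, any finite set of divisorial points occurs among the components of an admissible model.

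Given an admissible $\cY$, let $C$ be the normal model of $C_K$ whose components are the restrictions of those of $\cY$. Since $H$ is transitive on the extensions of a valuation of $K(C)$, the scheme $\cY$ is the normalization of $C$ in $F$. So $C$ maps to $X$, and $q$ extends to a finite morphism
$$\cY\longrightarrow\cC:=\cC(C).$$
It is flat in codimension $1$, so $\cC_k$ is reduced. The construction is compatible with enlarging $R$ and with domination of admissible models. \hfill$\square$
\end{cons}

Fix nonzero rational sections $\theta$ of $\omega_Y$ and $\lambda$ of $\omega_{Y/\cC_K}^{-1}$. Then $\eta=\theta\otimes\lambda$ is a rational section of $q^*\omega_{\cC_K}$. Given a divisorial point $y$, choose an admissible model $\cY'\to\cC'$, over an enlargement $R'$, of which $y$ is a component. Near the generic point of $y$, both $\cY'$ and $\cC'$ are smooth over $R'$. We define
$$o_y(\theta),\qquad\delta(y),\qquad w(y)=o_y(\theta)+\delta(y)$$
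to be the orders, measured by $v_y$, of $\theta$ in $\omega_{\cY'/R'}$, of $\lambda$ in $\omega_{\cY'/\cC'}^{-1}$ and of $\eta$ in the pullback of $\omega_{\cC'/R'}$. They depend only on $y$. We use the notation $o_y$ for other $1$-forms as well.

To compute $\delta$, let $W=Y\times_{\cC_K}Y$, with projections $p_1,p_2$. Let $B$ be the $r$-dimensional $F$-algebra of functions on the generic fibre of $p_1$, and $I\subset B$ the ideal of the diagonal. For a finite flat Gorenstein algebra $\Lambda$ over a ring $A$, with an augmentation $\varepsilon\colon\Lambda\to A$, duality gives
\begin{equation}\label{eqDual}
\Ann_\Lambda(\ker\varepsilon)=\Hom_\Lambda(A,\Lambda)=\varepsilon^*\omega_{\Lambda/A}^{-1}.
\end{equation}
Since $\omega_{W/Y}=p_2^*\omega_{Y/\cC_K}$, this identifies $\lambda$ with a generator of the line $\Ann_B(I)$.

Let $A$ be a complete discrete valuation ring, with valuation $v_A$, whose fraction field $\hat F$ contains $F$. Put $\hat B=B\otimes_F\hat F$. For an $A$-submodule $\Lambda\subset\hat B$ whose span contains $\lambda$, set
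$$\ord(\lambda;\Lambda)=\sup\{v_A(c)\ :\ c\in\hat F^\times,\ \lambda\in c\Lambda\}.$$
If $\Lambda$ spans $\hat B$ and is generated by finitely many vectors $e_i$, then, in any basis of $\det\hat B$,
\begin{equation}\label{eqMinors}
\ord(\lambda;\Lambda)=\min v_A(\lambda\wedge e_{i_2}\wedge\dots\wedge e_{i_r})-\min v_A(e_{i_1}\wedge\dots\wedge e_{i_r}).
\end{equation}

\begin{lemm}\label{lemTrunc}
Let $\Lambda_0\subset\hat B$ be a finite $A$-subalgebra which spans $\hat B$. Let $\sigma\in I\hat B$ and $\Lambda=\Lambda_0[\sigma]$. Let $\Lambda_\diag$ be the local ring of $\Lambda$ at the closed point of the diagonal section. Then
$$\ord(\lambda;\Lambda_\diag)=\ord(\lambda;\Lambda)=\ord\Big(\lambda;\sum_{j<r}\sigma^j\Lambda_0\Big).$$
\end{lemm}

\begin{proo}
The algebra $\Lambda$ is quasi-finite over the henselian ring $A$, so $\Lambda_\diag$ is a direct factor. As $\lambda$ is supported on the diagonal, the first equality follows.

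Let $Q\in A[T]$ be a primitive scalar multiple of the characteristic polynomial of $\sigma$. By Hensel's lemma $Q=Q_1Q_2$, where $Q_1$ is monic and $Q_2$ reduces to a nonzero constant. Suppose that $c\lambda=\sum_jb_j\sigma^j$ with $b_j\in\Lambda_0$. Let $h_j$ be the remainder of $T^j$ modulo $Q_1$. Since $\sigma\lambda=0$ and $Q(\sigma)=0$, we have
$$Q_2(0)\,c\lambda=Q_2(\sigma)\,c\lambda=\sum_jb_j\,(Q_2h_j)(\sigma).$$
Here $Q_2(0)$ is a unit and $\deg Q_2h_j<r$. This proves the second equality.
\end{proo}

Fix an admissible model $\cY_0\to\cC_0$ such that the components of $\cY_{0,k}$ are smooth. We cover $\cY_0$ by finitely many affine opens $U$, each of them \'etale over
$$N=\Spec R[t]\qquad\text{or}\qquad N=\Spec R[t,u]/(tu-a),\quad a\neq0.$$
For each $U$ put $\tau=p_2^*t-p_1^*t\in I$. Choose generators $b_i$ of the image of $\cO(U\times_{\cC_0}\cY_0)$ in $B$, which is a finite $\cO(U)$-module. Consider the finitely many vectors $\tau^jb_i$ with $j<r$, and give $\tau^jb_i$ the weight $j$. Fix a basis of $\det B$. Let $\phi_\alpha\in F$ be the nonzero determinants of $r$ of these vectors, with total weights $m_\alpha$. Let $\psi_\beta\in F$ be the nonzero determinants of $\lambda$ and $r-1$ of these vectors, with total weights $n_\beta$. Set
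$$\Phi(y,s)=\min_\beta\big(v_y(\psi_\beta)-n_\beta s\big)-\min_\alpha\big(v_y(\phi_\alpha)-m_\alpha s\big).$$

\begin{prop}\label{propFormula}
Let $y$ be a divisorial point whose centre on $\cY_0$ lies in $U$. Then $\Phi(y,s)$ is a nondecreasing function of $s$, and
$$\delta(y)=\Phi\big(y,o_y(dt)\big).$$
\end{prop}

\begin{proo}
Enlarge $R$ so that $y$ is a component of an admissible model $\cY'\to\cC'$ dominating $\cY_0\to\cC_0$. Let $\cO_y$ be its local ring, with completion $A$. Let $\Lambda_0$ be the image of $\cO(\Spec A\times_{\cC_0}\cY_0)$ in $\hat B$; the $b_i$ generate it. For $\rho\in K^\times$, formula (\ref{eqMinors}) and lemma \ref{lemTrunc} give
$$\Phi(y,v(\rho))=\ord\big(\lambda;\Lambda_0[\tau/\rho]_\diag\big)=\ord\big(\lambda;\Lambda_0[\tau/\rho]\big).$$
The last ring grows with $v(\rho)$. Since we may enlarge $R$, this proves monotonicity.

After enlarging $R$ again, the restriction of $v_y$ to $K(t)$ is the Gauss valuation of $t'=(t-c)/\rho$ for some $c,\rho\in K$. Its ring $\cO'=R[t']_{(\pi)}$ contains $\cO(N)$. The subring $\cO(U)\otimes_{\cO(N)}\cO'$ of $\cO_y$ is \'etale over $\cO'$, hence normal, so $\cO_y$ is one of its local rings. Two things follow. First, $dt'$ generates $\omega$ at $y$, so $o_y(dt)=v(\rho)$. Second, $\cO_y$ is a local ring of $U'=\Spec\cO(U)[t']$, where $\cO(U)[t']$ is taken inside $F$.

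Now $\Lambda_0[\tau/\rho]=\Lambda_0[p_2^*t']$. Hence $\Lambda_0[\tau/\rho]_\diag$ is the local ring, at the diagonal closed point, of the schematic closure of $\Spec\hat B$ in $\Spec A\times_{\cC_0}U'$. As $U'$ and $\cY'$ agree near $y$, we may replace $U'$ by $\cY'$. The closure is then $\Spec A\times_{\cC'}\cY'$. Indeed, this scheme is flat over $A$ and has generic fibre $\Spec\hat B$; and it is closed in $\Spec A\times_{\cC_0}\cY'$, because $\cC'\to\cC_0$ is representable and separated. By (\ref{eqDual}), the order of $\lambda$ in its ring is $\delta(y)$.
\end{proo}

\begin{theo}\label{theoNodal}
After enlarging $R$, the marked curve $(\cC_K,\Sigma_K)$ has a nodal model.
\end{theo}

\begin{proo}
There are three steps:
\begin{trivlist}
\itemn{1} We choose an admissible model $\cY\to\cC$ such that $w$ is affine on the edges and half-lines of the skeleton of $\cY$, and does not decrease off the skeleton.
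\itemn{2} We bound the slope of $w$ along the half-lines.
\itemn{3} We deduce that $(\cC,\Sigma+\cC_k)$ is lc.
\end{trivlist}
The theorem then follows from lemma \ref{lemLC}(ii).

\smallskip

We prove (1). Enlarging $R$, choose a finite $H$-stable set $P\subset Y(K)$ as follows. It contains $q^{-1}(\Sigma_K)$, the zeros and poles of $\theta$ and $\lambda$, and the zeros and poles of $dt$, $\phi_\alpha$, $\psi_\beta$ for each $U$. It is also so large that the stable model $\cY$ of $(Y,P)$ dominates $\cY_0$. This model is admissible. Its skeleton $\Gamma$ has a vertex for each component, an edge for each node, and a half-line for each point of $P$. Let $y\mapsto\bar y$ be the retraction onto $\Gamma$. The following standard properties are read off from the local equations of $\cY$ (see \cite{BPR}).
\begin{trivlist}
\itemn{a} The centre of $\bar y$ on $\cY$ is a generization of the centre of $y$.
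\itemn{b} A divisor $\Xi$ supported on $\cY_k$ and the closure of $P$ is $\bbQ$-Cartier, and $v_y(\Xi)=v_{\bar y}(\Xi)$. This function is affine on edges and half-lines. Its slope on the half-line of $P_0\in P$ is $\ord_{P_0}\Xi$.
\itemn{c} If the divisor of a $1$-form $\vartheta$ on $Y$ is supported in $P$, then $o_y(\vartheta)\geq o_{\bar y}(\vartheta)$. This function is affine on edges and half-lines. Its slope on the half-line of $P_0$ is $\ord_{P_0}\vartheta+1$.
\end{trivlist}
Choose $U$ containing the centre of $y$. By (a) it contains the centre of $\bar y$, and by (b) we have $\Phi(y,\cdot)=\Phi(\bar y,\cdot)$. So proposition \ref{propFormula} and (c) give
\begin{equation}\label{eqMono}
w(y)=o_y(\theta)+\Phi(\bar y,o_y(dt))\ \geq\ o_{\bar y}(\theta)+\Phi(\bar y,o_{\bar y}(dt))=w(\bar y).
\end{equation}
A single $U$ serves for a whole closed edge or half-line. There the formula shows that $w$ is piecewise affine, with finitely many breaks, all at divisorial points. Enlarge $R$ and add the $H$-orbits of the breaks to the set of vertices. We get a new admissible model with the same skeleton, on which $P$ still specializes to distinct smooth points. We denote it by $\cY\to\cC$.

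\smallskip

We now prove (2). Let $P_0\in P$, and let $e\geq0$ be its multiplicity in $q^*\Sigma_K$. We claim that
\begin{equation}\label{eqSlope}
\text{the slope of $w$ on the half-line of $P_0$ is at least }\ord_{P_0}\eta+e.
\end{equation}
Choose $U$ containing the specialization of $P_0$. Then $z=t-t(P_0)$ is a local parameter at $P_0$. Let $A=K[[z]]$ and $\Lambda_0=\cO(\Spec A\times_{\cC_K}Y)$, which is generated by the $b_i$. By (\ref{eqDual}) we have $\ord(\lambda;\Lambda_0)=\ord_{P_0}\lambda$. Along the half-line, $o_y(dt)$ has slope $1$. Looking far out along it, we find that the slope of $\delta$ is
$$\min_\beta(\ord_{P_0}\psi_\beta-n_\beta)-\min_\alpha(\ord_{P_0}\phi_\alpha-m_\alpha)=\ord\big(\lambda;\Lambda_0[\tau/z]\big),$$
where the equality comes from (\ref{eqMinors}) and lemma \ref{lemTrunc}. By (c), it remains to see that this number is at least $\ord_{P_0}\lambda+e-1$. This is clear if $e=0$, since $\Lambda_0\subset\Lambda_0[\tau/z]$.

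If $e\geq1$, let $\cD\to\cC_K$ be the stack of $e$-th roots of $\Sigma_K$. It is smooth, and its relative dualizing sheaf is given by $e-1$ times the root divisor. On a small neighbourhood $Y^\circ$ of $P_0$, the map $q$ lifts to a quasi-finite, hence flat, map $Y^\circ\to\cD$ under which the root divisor pulls back to $P_0$. The scheme $Y^\circ\times_\cD Y^\circ$ is closed in $(Y^\circ\times_{\cC_K}Y^\circ)\times\mathbb G_m$, the last coordinate being $p_2^*z/p_1^*z=1+\tau/z$. It is flat over $Y^\circ$. So after base change to $A$, its local ring at the diagonal point is $\Lambda_0[\tau/z]_\diag$. By (\ref{eqDual}), our number is the order of $\lambda$ in
$$\omega_{Y^\circ/\cD}^{-1}=\omega_{Y^\circ/\cC_K}^{-1}\big((e-1)P_0\big).$$
This order is $\ord_{P_0}\lambda+e-1$, which proves (\ref{eqSlope}).

\smallskip

Finally we prove (3). View $\eta$ as a rational section of the reflexive pullback of $\omega_{\cC/R}(\Sigma)$ to $\cY$, and let $\Xi$ be its divisor. By (b) it is $\bbQ$-Cartier. Taking norms over slices, we see that $K_{\cC/R}+\Sigma$ is $\bbQ$-Cartier too. We have $v_y(\Xi)=w(y)$ at the vertices, and $\ord_{P_0}\Xi=\ord_{P_0}\eta+e$. So $w(y)-v_y(\Xi)$ vanishes on the edges by (1), and it is nonnegative on the half-lines by (\ref{eqSlope}). With (\ref{eqMono}) and (b) we get
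\begin{equation}\label{eqPos}
w(y)\geq v_y(\Xi)\qquad\text{for every divisorial point }y.
\end{equation}

Let $\varphi\colon\cC^\flat\to\cC$ be a model over $R$, and $E$ a component of $\cC^\flat_k$ of multiplicity $m$. Let $b$ be the coefficient of $E$ in $K_{\cC^\flat/R}-\varphi^*(K_{\cC/R}+\Sigma)$. The log discrepancy of $E$ is $b-m+1$, so we must show that $b\geq m-1$. Normalize $v$ by $v(\pi)=1$.

Let $\cO$ be the local ring of a chart at a generic point of $E$, with uniformizer $\varpi$. Choose an enlargement $R'=R[\pi']$, of degree $\ell$ and with uniformizer $\pi'$, over which the divisorial points above $E$ are components of an admissible model. By construction \ref{consCover}, the normalization $\tilde\cO$ of $\cO\otimes_RR'$ has reduced special fibre. Let $\mathfrak c$ be the conductor. The dualizing module of $\tilde\cO$ over $R'$ is $\mathfrak c$ times the pullback of $\omega_{\cO/R}$. Each maximal ideal $\mathfrak p$ of $\tilde\cO$ lies on a component below some divisorial point $y$. With $v_{\mathfrak p}$ extending $v$, inequality (\ref{eqPos}) reads
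$$0\leq w(y)-v_y(\Xi)=b/m-v_{\mathfrak p}(\mathfrak c).$$
The powers $1,\pi',\dots,\pi'^{\ell-1}$ form a basis of $\cO\otimes_RR'$ over $\cO$. So $\pi'^{\ell-1}/\varpi$ does not lie in this ring, nor in $\mathfrak c$. Hence $v_{\mathfrak p}(\mathfrak c)>1-1/\ell-1/m$ for some $\mathfrak p$. Both $v_{\mathfrak p}(\mathfrak c)$ and $1/m=v_{\mathfrak p}(\varpi)$ lie in $\frac1\ell\bbZ$, so $v_{\mathfrak p}(\mathfrak c)\geq1-1/m$. Thus $b\geq m-1$.
\end{proo}

\begin{coro}\label{coroExist}
After enlarging $R$, every stable map over $K$ extends to a stable map over $R$.
\end{coro}

\begin{proo}
Enlarge $R$ so that the normalization $\cN_K$ of $\cC_K$ and its conductor $D_K$ are smooth, with geometrically connected components. Then $\cC_K$ is the pinching of $\cN_K$ along a flat map $D_K\to\bar D_K$ of degree $2$. Each component of $\cN_K$, marked by $D_K+\Sigma_K$, is a stable map. By theorem \ref{theoNodal} and lemma \ref{lemContract}, after enlarging $R$ these components have stable models. Let $(\cN,D+\Sigma)$ be their disjoint union.

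The stack $D$ is smooth over $R$ and finite over $\cX$, so it is the normalization of $\cX$ in $D_K$. Let $\bar D$ be the normalization of $\cX$ in $\bar D_K$. It is normal of relative dimension $0$, hence regular. So the induced finite map $D\to\bar D$ is flat of degree $2$. Pinch $\cN$ along it as in \ref{secDef}(iv). We obtain a family $\cC$ extending $\cC_K$, whose special fibre is the pinching of $\cN_k$ along the reduced divisor $D_k$ of its smooth locus. This fibre is nodal, and $\olog$ pulls back to $\omega_{\cN/R}(D+\Sigma)$, which is ample over $\cX$. The special fibres of $\cC$ and of the $\Sigma_i$ are connected, by Zariski's theorem applied to their coarse spaces.
\end{proo}

\subsection{The moduli stack}

\begin{prop}\label{propAlg}
The stack $\cK_n(\cX)$ is algebraic and locally of finite presentation over $S$, with affine diagonal.
\end{prop}

\begin{proo}
We first check that conditions (i) and (ii) of definition \ref{defStable} are open, for proper flat stacks with finite diagonal and flat closed substacks. We may assume that the base is noetherian. It is standard that the fibres are reduced, Gorenstein and of pure dimension $1$ over an open set. On this set, connectedness is open by semicontinuity of $h^0(\cO)$, and the conditions on the markings are open for the same reasons. Reducedness of the conductor is constructible: spread out the normalization of a geometric generic fibre, together with its conductor. It is stable under generization by lemma \ref{lemLC}(i). So it is open.

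For $m\geq1$, let $\cK^{(m)}$ be the substack defined by the following conditions on each geometric fibre: $R^if_*\olog^m=0$ for $i>0$, and $\olog^m$ is very ample relative to $f$. Apply cohomology and base change to the representable morphism $f$ over the charts of $\cX$, and use the properness of $\cX$. We see that the $\cK^{(m)}$ are open and cover $\cK_n(\cX)$. For a $T$-point of $\cK^{(m)}$, the sheaf $\cE=f_*\olog^m$ is finitely presented, $T$-flat and compatible with base change, and $\cC$ is a closed substack of $\bbP(\cE)$. Therefore $\cK^{(m)}$ is the stack of the following data.
\begin{trivlist}
\itemn{1} A finitely presented $T$-flat sheaf $\cE$ on $\cX_T$.
\itemn{2} Finitely presented $T$-flat closed substacks $\Sigma_i\subset\cC\subset\bbP(\cE)$, subject to open conditions. These are (i) and (ii) of definition \ref{defStable}, the fibrewise vanishing of $R^if_*\cO(1)$ for $i>0$, and the bijectivity of $\cE\to f_*\cO(1)$.
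\itemn{3} An isomorphism $\cO(1)|_\cC\simeq\olog^m$.
\end{trivlist}
For a separated stack of finite presentation, the stack of flat sheaves with proper support is algebraic with affine diagonal, and the Hilbert functor is a separated algebraic space (\cite{Ha1}, theorem 8.1 and \cite{HR}). Isomorphisms between two line bundles on a proper flat stack are represented by an affine scheme over the base (\cite{Ha2}, theorem D). All three are locally of finite presentation. These results apply to (1), (2) and (3) in turn. The claim on the diagonal follows, since locally on the base any two stable maps lie in a common $\cK^{(m)}$.
\end{proo}

\begin{prop}\label{propBound}
The stack $\cK_n(\cX;d,\kappa)$ is of finite type over $S$.
\end{prop}

\begin{proo}
We may assume that $S$ is affine. Choose a finite surjective morphism $Z\to\cX$ from a scheme, and let $\cF$ be the direct image of $\cO_Z$. Since $Z$ is finite over $X$, the bundle $L$ is ample on $Z$. Choose $c,r_0\geq1$ such that $\cF|_Z\otimes L^c$ is generated by $r_0$ global sections.

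Take a stable map over an algebraically closed field, with normalization $\cN$ and conductor $D$. For a component $\cN_j$, let $Y_j$ be the normalization of a reduced component of $\cN_j\times_\cX Z$ which dominates it. Write $q_j\colon Y_j\to\cN_j$ for the cover, $r_j$ for its degree and $g_j$ for the genus of $Y_j$. Let $d_j$ and $\kappa_j$ be the degrees of $L$ and $\olog$ on $\cN_j$. Put $W_j=Y_j\times_{\cN_j}Y_j$ and $\cB_j=p_{1*}\cO_{W_j}$.

The sheaf $\cB_j=q_j^*q_{j*}\cO_{Y_j}$ is generically a quotient of the pullback of $\cF|_Z$. Hence
$$r_j\leq r_0,\qquad\deg\cB_j\geq-c\,r_j^2d_j.$$
Also $\cB_j^\vee=p_{1*}p_2^*\omega_{Y_j/\cN_j}$. Comparing Euler characteristics gives
$$-2\deg\cB_j=r_j\deg\omega_{Y_j/\cN_j}=r_j\,(2g_j-2-r_j\deg\omega_{\cN_j}).$$
It follows that
$$-2\leq2g_j-2\leq r_j\,(\deg\omega_{\cN_j}+2c\,d_j).$$
If $d_j>0$, then $d_j\geq1/r_0$ and $\kappa_j\geq-2-2cd_j$. If $d_j=0$, then $\kappa_j\geq1/r_0$ by stability. As $\sum d_j=d$ and $\sum\kappa_j=\kappa$, the number of components and all the $\kappa_j$ are bounded. The displayed relations then bound $\deg\omega_{\cN_j}$, $g_j$, $\chi(\cO_{W_j})$ and the degree of $q_j^*(D+\Sigma)$.

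Put $Y=\coprod Y_j$. The stable map is determined by the following data:
\begin{trivlist}
\itemn{1} the morphism $Y\to Z$;
\itemn{2} the subscheme $W=Y\times_\cN Y$ of the projective scheme $Y\times_\cX Y$;
\itemn{3} the divisors $D_Y$ and $\Sigma_{i,Y}$ pulled back to $Y$;
\itemn{4} the subscheme $W'=D_Y\times_{\bar D}D_Y$ of the finite scheme $D_Y\times_\cX D_Y$.
\end{trivlist}
The subschemes in (2) and (4) are closed, because $\cN$ and $\bar D$ are representable and separated over $\cX$. We recover $\cN=[Y/W]$ and $\bar D=[D_Y/W']$ with their maps to $\cX$, and then $\cC$ by pinching.

Our bounds leave finitely many Hilbert polynomials for each datum. So the data are parametrized by an $S$-scheme of finite type. They are subject to the following constructible conditions: $W$ and $W'$ are finite flat subgroupoids, the divisors are $W$-stable, $W'$ contains the restriction of $W$, and the resulting map $D\to\bar D$ has degree $2$. On a finite stratification of the locus where they hold, we can form the quotients and the pinching in families. Restrict to the open set where the result is a stable map with invariants $d,\kappa$. This is an $S$-scheme of finite type which surjects onto $\cK_n(\cX;d,\kappa)$.
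\end{proo}

\begin{theo}\label{theoMain}
The stack $\cK_n(\cX;d,\kappa)$ is a proper algebraic $S$-stack with finite diagonal.
\end{theo}

\begin{proo}
By propositions \ref{propAlg} and \ref{propBound}, it is algebraic of finite type with affine diagonal. The valuative criteria may be checked on complete discrete valuation rings with algebraically closed residue field. By proposition \ref{propUnique} the diagonal is proper, hence finite. Corollary \ref{coroExist} then gives properness.
\end{proo}

\subsection{Applications to twisted maps and group scheme actions}

\begin{coro}\label{coroTame}
If $\cX$ is tame, the stack of $n$-marked twisted stable maps of genus $g$ and degree $d$ of {\rm\cite{AOV}} is open and closed in $\cK_n(\cX;d,2g-2+n)$.
\end{coro}

\begin{proo}
A twisted curve is nodal in our sense, and its sheaf $\olog$ is the pullback of that of its coarse curve. So twisted stable maps are exactly the stable maps whose source is a twisted curve. Every source is tame, being representable over $\cX$. Hence this condition is open by \cite{AOV}, proposition 2.3. The substack is proper by \cite{AOV}, theorem 4.3, so it is closed by theorem \ref{theoMain}.
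\end{proo}

Let $G$ be a finite flat group scheme over $S$. A stable map to $\rB G$ over $T$ amounts to a flat projective $T$-scheme $Y$ with an action of $G$ and $G$-stable divisors $P_i$, subject to two conditions. The stack $[Y/G]$ with the divisors $[P_i/G]$ must satisfy (i) and (ii) of definition \ref{defStable}, and $\omega_{Y/T}(\sum P_i)$ must be ample. We call such an object a {\em stable $G$-curve}. The fibres of $Y$ itself need not be nodal, or even reduced. Theorem \ref{theoMain} becomes:

\begin{coro}\label{coroG}
For any finite flat group scheme $G$ over $S$, the $n$-marked stable $G$-curves with $\omega_Y(\sum P_i)$ of given degree form a proper algebraic $S$-stack with finite diagonal.

In particular, let $G$ be finite flat over $R$. Let $Y_K$ be a $G_K$-torsor over a smooth projective curve of genus $\geq2$, or a smooth projective curve of genus $\geq2$ with an action of $G_K$. After enlarging $R$, it extends uniquely to a stable $G$-curve.\hfill$\square$
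\end{coro}

So every finite flat model of $G_K$ selects its own canonical model of $Y_K$. This complements \cite{Ro}, where the model of $Y_K$ is given and selects a model of the group.

The theorem also applies to $\cX=\overline{\mathcal M}_{\gamma,\nu}$ over $\bbZ$. It gives proper moduli for surfaces fibred in stable curves in all characteristics, including those that divide the orders of automorphism groups of the fibres.

\section{Examples}

Reducedness, the Gorenstein property and seminormality descend along faithfully flat morphisms. Moreover a curve has reduced conductor exactly when it is seminormal. So $[Y/G]$ is nodal wherever $Y$ is nodal. We use this remark below.

\subsection{Galois covers}

\begin{exam}
Let $E'\to E$ be an isogeny of elliptic curves over $R$. Assume that its kernel $\cG$ is connected and has generic fibre $G=\bbZ/p\bbZ$. Mark the origin of $E_K$. For the target $\rB\cG$, the stable limit is $E$ itself.

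For the target $\rB G$, the $p$ points of the kernel must be separated. They are equidistant, so one blowing-up is enough. It gives a model $Y$ of $E'_K$ with special fibre $E'_k\cup\bbP^1$. The group $G$ acts trivially on $E'_k$ and by translations on $\bbP^1$. The limit is $[Y/G]$. Its components are $E'_k\times\rB G$ and $[\bbP^1/G]$, on which $\olog$ has degrees $1/p$ and $(p-1)/p$. In \cite{AR}, \S~4.2, the same curve $Y$ is made into a torsor under a group scheme which changes from one component to the other.
\end{exam}

\begin{exam}
Generic stabilizers remain even if one passes to the effective model. In \cite{Ro}, example 2.2.2, a $\bbZ/p^2\bbZ$-cover of the affine line, due to Sa{\"\i}di, has a model $Y$ with cuspidal special fibre $Z_2^p=Z_1^{p(p-1)+1}$. For $p>2$ the effective model $\cG$ has special fibre $\alpha_p^2$, which acts by
$$(Z_1,Z_2)\longmapsto(Z_1,\ Z_2+v_2+v_1Z_1^{p-1}).$$
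Every point has a stabilizer of order $p$. The subgroup $v_1=0$ acts freely, with quotient $\Spec k[Z_1]$. Hence $[Y_k/\cG_k]$ is a gerbe over this line. So $[Y/\cG]$ is smooth over $R$, although $Y$ is not smooth and is not a torsor over the affine line.
\end{exam}

\subsection{Infinitesimal group schemes}

Here $R$ is an enlargement of $k[[\pi]]$, where $k$ has characteristic $p$, and $G=\alpha_p$. In this subsection $\pi$ keeps its original meaning.

\begin{exam}
Let $Y_0\to C$ be a nontrivial $G$-torsor over a smooth projective $k$-curve of genus $g\geq2$. Locally it has an equation $z_0^p=h$, and the $dh$ glue to a regular form on $C$. Let this form have $N$ zeros, of orders $m_i-1$. Near each of them we can write, \'etale locally, $h=x^m$ with $m=m_i$ prime to $p$.

Let $\epsilon\in G$ act on $Y_0\otimes R$ by $z_0\mapsto z_0+\pi\epsilon$. The generic fibre is the torsor $z^p=h/\pi^p$, where $z=z_0/\pi$. On the special fibre the action is trivial, and the quotient stack is not nodal at the cusps of $Y_0$.

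At each zero choose $\rho$ with $\rho^m=\pi$, and blow up $C_R$ along $(x,\rho^p)$. Over the affine part of the new component, with coordinate $x'=x/\rho^p$, define $Y$ by $z^p=x'^m$. The action is free there. Elsewhere let $Y$ be the normalization in the function field of $Y_0\otimes K$. Near the new node $Y$ has the equation $uu'=\rho$, where $u^p=x$ and $u^m=z_0$. There $G$ acts through the regular vector field
$$\tfrac1m\,u'^m\,(u\partial_u-u'\partial_{u'}).$$
So $[Y/G]$ is nodal.

The fibre $Y_k$ consists of the normalization of $Y_0$, with trivial action, and of $N$ cuspidal rational tails. The sheaf $\omega_Y$ has degree $2g-2+N$ on the first component and $(p-1)(m_i-1)-1$ on the tails. These numbers are positive, and they add up to $p(2g-2)$ as they should. Thus $Y$ is the stable limit. New components appear although the base curve is constant and has no markings.
\end{exam}

\begin{exam}\label{exPinch}
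Let $p=2$, and let $G$ act on $Y=\Spec R[x,y]/(x^2-\pi y)$ by $x\mapsto x+\epsilon y$. The generic fibre is smooth and the special fibre is a double line. The scheme $Y\times^G\mathbb G_a$ is a smooth chart of $[Y/G]$. If $u$ is the coordinate of $\mathbb G_a$, the chart has coordinates $\xi=x+uy$, $y$ and $s=u^2$, with equation
$$\xi^2=sy^2+\pi y.$$
Its special fibre $\xi^2=sy^2$ is reduced. At the generic point of the line $\xi=y=0$ it has a node, with residue extension $k(\sqrt s)/k(s)$. So the inseparable nodes allowed in our definition do occur as degenerations of smooth curves.
\end{exam}

\end{document}
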